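\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\H{\mathcal{H}}
\def\L{\mathcal{L}}
\def\M{\mathbb{M}}
\def\Ms{\mathbb{M}^{n\times n}_{sym}}
\def\d{\,\mathrm{d}}
\def\e{\varepsilon}
\def\dv{\mathrm{div}\,}
\def\Id{\mathrm{Id}}
\def\euno{\mathrm{e}_1}
\def\edue{\mathrm{e}_2}
\newcommand{\res}{\mathop{\llcorner}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Displacements in Hencky plasticity have bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that in Hencky's theory of perfect plasticity every equilibrium displacement, a priori only a function with Bounded Deformation, has locally Bounded Variation. This holds in every dimension, for the von Mises and for any other smooth and positively curved yield surface, and also for a class of convex functionals on $BD$ with arbitrarily degenerate ellipticity. The result fails for yield surfaces with corners.
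\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A perfectly plastic body cannot carry stresses whose deviatoric part lies outside a given bounded convex set $K$. In the static theory of Hencky, the displacement $u:\Omega\subset\R^n\to\R^n$ then minimizes an energy of the form
\begin{equation}\label{e:energy}
\int_\Omega f\big(e(u)\big)\d x-\int_\Omega b\cdot u\d x,\qquad e(u):=\tfrac12(\nabla u+\nabla u^t),
\end{equation}
where $b$ is the body force and $f$ is convex and grows only linearly in the deviatoric directions. Strains may thus concentrate, and Korn's inequality gives no help because it fails in $L^1$, as shown by Ornstein \cite{Orn} (see also \cite{CFM,KK}). For this reason the existence theory \cite{AG,KT,Suq,Tem} is set in the space $BD(\Omega)$, in which only the symmetric part $Eu$ of the distributional derivative $Du$ is required to be a measure.

The space $BD$ is strictly larger than $BV$, and the difference is a serious one. Truncations, the chain rule and the coarea formula are not at hand. The singular part $E^su$ has a symmetrized rank-one polar \cite{DPR16}, but its structure is less rigid than in $BV$ (see \cite{ACD,DPR20}), and $BV$ is not even norm dense in $BD$ \cite{LN}. The work of Caroccia, Focardi and Van Goethem \cite{CFV} on integral representation illustrates the point well. They are led to assume a continuity property under infinitesimal rotations which is unnecessary in $BV$, and in their last section they trace this back to the missing information on the skew-symmetric part of $Du$ for maps in $BD\setminus BV$.

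The known maps in $BD\setminus BV$ are all built on purpose. It is therefore natural to ask whether they ever occur in the problem for which $BD$ was introduced: \emph{is the full gradient of a minimizer of \eqref{e:energy} a measure?}

The available regularity theory does not answer this question. For the von Mises criterion the stress is in $W^{1,2}_{loc}$, by the results of Seregin \cite{Ser} and of Bensoussan and Frehse \cite{BF}, and $u$ is regular in the elastic zone (see \cite{FS}; for stress regularity with more general yield criteria see \cite{BGM}). The stress, however, does not determine the size of the plastic strain. Integrability of the full gradient has been obtained for integrands satisfying $D^2f(\xi)\geq c(1+|\xi|)^{-a}$ with $a$ small: for $a<1+\frac1n$ by Gmeineder and Kristensen \cite{GK}, for $a<1+\frac2n$ by Gmeineder \cite{Gm}, and for locally bounded minimizers up to $a=3$ by Beck, Eitler and Gmeineder \cite{BEG}. All these results show that $u\in W^{1,1}_{loc}$. Such a conclusion is false in perfect plasticity, where $f$ is affine along half-lines and minimizers do have jumps and Cantor parts.

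In Theorem~\ref{t:main} we give an affirmative answer. In particular, \emph{every local minimizer of the Hencky energy belongs to $BV_{loc}$}, in any dimension, for any elasticity tensor, and for any $C^2$ yield surface with positive curvatures (Theorem~\ref{t:hencky}). The same is true for a class of radial integrands in which the exponent $a$ is arbitrarily large (Theorem~\ref{t:radial}). Boundedness of $u$ is not assumed. To the best of our knowledge the result is new already for $n=2$ and the von Mises criterion. As a consequence the singular plastic strain, Cantor part included, is a superposition of tangential slips along rectifiable hypersurfaces (Corollary~\ref{c:slips}).

The main ingredient is a substitute for Korn's inequality in $L^1$, Theorem~\ref{t:korn}. By the flow rule the strain has the form $e(u)=\mu N+F$, where the direction $N$ and the remainder $F$ are functions of the stress and so have a derivative, while the multiplier $\mu\geq1$ is only integrable. We show that this is enough to bound $\nabla u$ in $L^1$. On two-dimensional slices the rotation $w$ and $\mu$ solve a first order system. Where the system is elliptic or nearly parabolic, an anisotropic weak type estimate applies with a small constant. Where it is hyperbolic, two combinations of $w$ and $\mu$ are transported along transversal directions, and this makes the set where $|w|$ is much larger than $\mu$ small. In both cases we gain a power over the usual weak $L^1$ bound.

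Several tools come from earlier work. The transport relations are a differentiated form of Geiringer's equations in slip-line theory \cite{Hill}. Lemma~\ref{l:wedge} is an elementary relative of Gagliardo's inequality and of Serre's compensated integrability \cite{Serre}. Weak type Korn inequalities and staircase laminates are used in \cite{CFM}. The weighted stress estimate \eqref{e:stress1} follows the computation in \cite{Ser,BF,FS}. The idea of reaching every minimizer through a perturbed problem is taken from \cite{BS,GK}, though we use a smoothing penalization in place of Ekeland's principle.

The paper is organized as follows. Section~\ref{s:main} contains the statements of the two main theorems and Section~\ref{s:prel} some preliminaries. The skew-symmetric part of the gradient is analysed in Section~\ref{s:skew}, where Theorem~\ref{t:korn} is proved. Theorem~\ref{t:main} is established in Section~\ref{s:proof} and applied in Section~\ref{s:appl}. In the final Section~\ref{s:comments} we show that a yield surface with a corner does admit minimizers in $BD\setminus BV$, and we list the problems left open.

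\section{Main result}\label{s:main}

\subsection{Basic notation}
Throughout, $n\geq2$, $\Omega\subset\R^n$ is open, and
\[
q:=\frac n{n-1}.
\]
We write $B(x_0,\rho)$ for open balls, $B_\rho:=B(0,\rho)$, and $|E|$ for Lebesgue measure. The space $\Ms$ of symmetric matrices carries the product $\xi:\xi'=\xi_{ij}\xi'_{ij}$ and the associated norm. Repeated indices are summed. We set $(\nabla v)_{ij}=\partial_jv_i$, $a\odot a':=\frac12(a\otimes a'+a'\otimes a)$, and $\Delta_hg(x):=g(x+h)-g(x)$. For $a,a'\in\R^2$ we let $a^\perp:=(-a_2,a_1)$ and $a\wedge a':=a_1a_2'-a_2a_1'$. For $u\in BD_{loc}(\Omega)$, $Eu=e(u)\L^n+E^su$ is the Lebesgue decomposition of $Eu$. The letter $C$ denotes constants that may change from line to line.

\subsection{Framework and main result}
Let $\Pi:\Ms\to\Ms$ be either the identity or the deviatoric projection $\Pi\xi=\xi-\frac1n(\mathrm{tr}\,\xi)\Id$. Let $f:\Ms\to[0,+\infty)$ be convex and of class $C^1$, with $f(0)=0$. Writing $\sigma=Df(\xi)$ and $\sigma'=Df(\xi')$, we assume that for some $C_0>0$ and all $\xi,\xi'\in\Ms$:
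\begin{itemize}
\item[(H1)] $\frac1{C_0}\big(|\Pi\xi|+|\xi-\Pi\xi|^2\big)-C_0\leq f(\xi)\leq C_0\big(1+|\Pi\xi|+|\xi-\Pi\xi|^2\big)$;
\item[(H2)] there are Lipschitz maps $\mathsf m:\Ms\to[1,+\infty)$ and $\mathsf N,\mathsf F:\Ms\to\Ms$, with $|\mathsf N|\leq1$, such that
\[
\xi=\mathsf m(\xi)\,\mathsf N(\Pi\sigma)+\mathsf F(\sigma);
\]
\item[(H3)] $|\sigma-\sigma'|^2+\mathsf m(\xi)\,|\Pi(\sigma-\sigma')|^2\leq C_0\,(\sigma-\sigma'):(\xi-\xi')$.
\end{itemize}

\begin{remark}
In plasticity (H2) is the flow rule and (H3) expresses the curvature of the yield surface, see Section~\ref{s:appl}. By (H3), $Df$ is Lipschitz. No lower bound on $D^2f$ is imposed.
\end{remark}

Let $f^\infty(\xi):=\lim_{t\to+\infty}f(t\xi)/t$. For $u\in BD_{loc}(\Omega)$ and a Borel set $A\subset\Omega$ define
\[
\F(u,A):=\int_Af\big(e(u)\big)\d x+\int_Af^\infty\Big(\frac{\d E^su}{\d|E^su|}\Big)\d|E^su|.
\]
If $\Pi$ is the deviatoric projection, finiteness of $\F$ forces $\dv u\in L^2_{loc}$ and in particular $\mathrm{tr}\,E^su=0$. We call $u\in BD_{loc}(\Omega)$ a \emph{local minimizer} with body force $b$ if, for every open $A\Subset\Omega$, we have $\F(u,A)<+\infty$ and
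\begin{equation}\label{e:min}
\F(u,A)+\int_Ab\cdot z\d x\leq\F(u+z,A)\quad\text{for all $z\in BD(\Omega)$ with $\mathrm{spt}\,z\Subset A$.}
\end{equation}
Solutions of the relaxed boundary value problems in \cite{AG,KT,Tem} are local minimizers, whatever the boundary conditions.

\begin{theorem}\label{t:main}
Let $f$ satisfy (H1)-(H3) and let $b\in C^2(\Omega;\R^n)$. Then every local minimizer $u$ belongs to $BV_{loc}(\Omega;\R^n)$.

Moreover, for open sets $A\Subset A'\Subset\Omega$, $|Du|(A)$ is bounded by a constant depending only on $n$, $f$, $A$, $A'$ and on an upper bound for $\|b\|_{C^2(A')}+\|u\|_{L^1(A')}+\F(u,A')$.
\end{theorem}

The proof rests on the following estimate, in which no minimality is involved.

\begin{theorem}\label{t:korn}
Let $\gamma\in(0,\frac1{10}]$ and $\Lambda\geq1$. Let $v\in W^{2,2}(B_4;\R^n)$ satisfy
\[
e(v)=\mu N+F,\qquad\mu\geq1,\qquad|N|\leq1,
\]
with $\mu\in W^{1,2}(B_4)$ and $N,F\in W^{1,2}(B_4;\Ms)$. Set
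\begin{equation}\label{e:g}
\mathfrak g:=|v|^q+|F|^q+|\nabla F|+\mu+\mu|\nabla N|^2,
\end{equation}
and assume that
\begin{equation}\label{e:K}
\int_{B_4}\mathfrak g\d x\leq\Lambda,\qquad\int_{B_3}\mu\,|\Delta_hN|\d x\leq\Lambda|h|^\gamma\quad\text{for all $|h|<1$.}
\end{equation}
Then every entry $w=\frac12(\partial_jv_i-\partial_iv_j)$ of the skew-symmetric part of $\nabla v$ satisfies
\begin{equation}\label{e:tail}
\big|\big\{x\in B_1:\,|w|>\max\{L,2\mu\}\big\}\big|\leq C(n,\Lambda)\,L^{-1-\frac\gamma{16n^2}}\quad\text{for all $L\geq1$.}
\end{equation}
In particular, $\int_{B_1}|\nabla v|\d x\leq C(n,\gamma,\Lambda)$.
\end{theorem}

\section{Preliminaries}\label{s:prel}

\subsection{Preliminaries on $BD$}
Let $B$ be a ball of radius $\rho$. The embedding $BD(B)\hookrightarrow L^q$ is continuous, the embedding into $L^1$ is compact, and
\begin{equation}\label{e:poinc}
\|z\|_{L^1(B)}\leq C(n)\rho\,\|e(z)\|_{L^1(B)}\quad\text{for $z\in W^{1,2}_0(B;\R^n)$}
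\end{equation}
(see \cite{Tem}). As $f$ is convex, for $A$ open $\F(\cdot,A)$ is lower semicontinuous along sequences bounded in $BD(A)$ and converging in $L^1$ \cite[Theorem~2.34]{AFP}. If $\varrho_\delta$ is a standard mollifier, Jensen's inequality and $f(\xi+\xi')\leq f(\xi)+f^\infty(\xi')$ give
\begin{equation}\label{e:jensen}
\F(u*\varrho_\delta,A)\leq\F(u,A+B_\delta).
\end{equation}
We shall also use Bogovski\u\i's operator $\mathcal B$ on $B$ (see \cite[Section~III.3]{Galdi}). It is a linear right inverse of the divergence, bounded from the functions in $L^s(B)$ with zero average to $W^{1,s}_0(B;\R^n)$, simultaneously for all $s\in(1,+\infty)$.

\begin{lemma}\label{l:transl}
Let $s:=\frac{2n}{2n-1}$ and let $z\in W^{1,2}(\R^n;\R^n)$ have compact support. Then
\[
\|\Delta_hz\|_{L^s}\leq C(n)|h|^{1/2}\|e(z)\|_{L^1}.
\]
\end{lemma}
\begin{proof}
The Laplacian of $z$ equals $2\,\dv e(z)-\nabla\mathrm{tr}\,e(z)$. Hence $z=\mathcal K*e(z)$ for a kernel $\mathcal K$ which is smooth away from the origin and homogeneous of degree $1-n$. Since $1<s<q$ we have $\Delta_h\mathcal K\in L^s(\R^n)$, and by scaling its norm is at most $C|h|^{1-n+n/s}=C|h|^{1/2}$. Young's inequality concludes the proof.
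\end{proof}

\subsection{Three planar lemmas}
For a planar vector field $\varphi$ we set $w(\varphi):=\frac12(\partial_2\varphi_1-\partial_1\varphi_2)$. The first lemma is a weak type Korn inequality that does not see the component of the strain along a fixed definite matrix. The exponent $q\in(1,2]$ is the one fixed above.

\begin{lemma}\label{l:weak}
Let $A\in\M^{2\times2}_{sym}$ be positive or negative definite, and let $\kappa\geq1$ be the ratio of its eigenvalues. Let $\varphi\in W^{1,2}(\R^2;\R^2)$ have compact support and satisfy $e(\varphi)=\lambda A+G_1+G_2$, with $\lambda$ scalar, $G_1\in L^1$ and $G_2\in L^q$. Then for all $L>0$
\[
|\{|w(\varphi)|>L\}|\leq C\,\frac{\kappa^{1/2}}L\int|G_1|\d y+C\,\frac{\kappa^{q/2}}{L^q}\int|G_2|^q\d y,\qquad C=C(q).
\]
\end{lemma}
\begin{proof}
Let first $A=\pm\Id$. For $\phi:=\varphi_1+i\varphi_2$ and $e=e(\varphi)$ we have
\[
\partial_\zeta\phi=\tfrac12\dv\varphi-iw(\varphi),\qquad\partial_{\bar\zeta}\phi=\tfrac12(e_{11}-e_{22})+ie_{12},
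\]
where $\zeta=y_1+iy_2$. The second expression does not contain $\lambda$. The Beurling transform maps $\partial_{\bar\zeta}\phi$ to $\partial_\zeta\phi$, and it is of weak type $(1,1)$ and bounded on $L^q$ \cite[Chapter~II]{Stein}. This gives the claim.

In general, let $T:=(\pm A)^{-1/2}$ and $\tilde\varphi(y):=T\varphi(Ty)$. Then $e(\tilde\varphi)(y)=Te(\varphi)(Ty)T$ and $w(\tilde\varphi)(y)=(\det T)\,w(\varphi)(Ty)$. Moreover $TAT=\pm\Id$ and $|TG_iT|\leq\kappa^{1/2}(\det T)|G_i|$. We apply the first case to $\tilde\varphi$ at the level $L\det T$ and change variables back.
\end{proof}

\begin{lemma}\label{l:wedge}
Let $X,Y\in W^{1,1}(\R^2;\R^2)$ have compact support, vanish a.e.\ outside a set $G$, and satisfy $|X|,|Y|\leq1$. Then
\[
\Big|\int X\wedge Y\d y\Big|\leq|G|^{1/2}\big(\|\dv X\|_{L^1}+\|\dv Y\|_{L^1}\big).
\]
\end{lemma}
\begin{proof}
Let $\Gamma:=\frac1{2\pi}\log|\cdot|$, $\alpha_X:=\partial_i\Gamma*X_i$ and $\psi_X:=\partial_1\Gamma*X_2-\partial_2\Gamma*X_1$, so that $X=\nabla\alpha_X+(\nabla\psi_X)^\perp$, and similarly for $Y$. For smooth compactly supported fields the potentials are $O(1/|y|)$ and their gradients $O(1/|y|^2)$ at infinity. So $\nabla\alpha_X\wedge\nabla\alpha_Y$ and $\nabla\psi_X\wedge\nabla\psi_Y$ have zero integral, and
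\[
\int X\wedge Y=\int\big(\nabla\alpha_X\cdot\nabla\psi_Y-\nabla\psi_X\cdot\nabla\alpha_Y\big)=\int\big(\psi_X\,\dv Y-\psi_Y\,\dv X\big).
\]
The identity extends to the given fields by mollification. Finally, the integral of $|y-\cdot|^{-1}$ over a set of measure $|G|$ is largest for a disc centered at $y$, whence $|\psi_X|,|\psi_Y|\leq(|G|/\pi)^{1/2}$.
\end{proof}

The last lemma provides the characteristic directions near an indefinite matrix.

\begin{lemma}\label{l:null}
Let $\delta\in(0,1)$ and let $A_0\in\M^{2\times2}_{sym}$, $|A_0|\leq1$, have one eigenvalue $\geq\delta$ and one $\leq-\delta$. There are maps $\xi_\pm:\M^{2\times2}_{sym}\to\mathbb S^1$ and $c_\pm:\M^{2\times2}_{sym}\to\R$, with Lipschitz constants at most $C/\delta$, such that
\[
A\,\xi_\pm(A)=c_\pm(A)\,\xi_\pm(A)^\perp,\qquad\xi_+(A)\wedge\xi_-(A)\geq\frac\delta3\qquad\text{whenever }|A-A_0|\leq\frac\delta2.
\]
\end{lemma}
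\begin{proof}
In the ball $\{|A-A_0|\leq\delta/2\}$ the eigenvalues of $A$ are $a_+$ and $-a_-$, with $a_\pm\in[\delta/2,3/2]$. Their distance is at least $\delta$, so orthonormal eigenvectors $f_\pm$ can be chosen smoothly in this ball, with derivatives bounded by $C/\delta$. The unit vectors
\[
\xi_\pm:=\frac{\sqrt{a_-}\,f_+\pm\sqrt{a_+}\,f_-}{\sqrt{a_++a_-}}
\]
have derivatives bounded by $C/\delta$ and satisfy $A\xi_\pm\cdot\xi_\pm=0$. We set $c_\pm:=A\xi_\pm\cdot\xi_\pm^\perp$. Since $|\xi_+\wedge\xi_-|=2\sqrt{a_+a_-}/(a_++a_-)\geq\delta/3$, the sign of $\xi_+\wedge\xi_-$ is constant, and it is positive after possibly exchanging the labels. We extend all the maps by composing with the nearest point projection onto the ball.
\end{proof}

\section{Analysis of the skew-symmetric part of the gradient}\label{s:skew}

In this section we prove Theorem~\ref{t:korn}. We fix $\gamma\in(0,\frac1{10}]$, and we tie the level $L$ to a length $r\in(0,\frac1{10}]$ and to a degeneracy threshold $\delta$ by
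\begin{equation}\label{e:param}
L=r^{-2n},\qquad\delta=r^\gamma.
\end{equation}
Since $n(q-1)=q$, we have $L\,(rL)^{-q}=r^q\leq r$. For a square $Q\subset\R^2$, $tQ$ is the concentric square dilated by the factor $t$.

\subsection{The estimate on a square}

\begin{proposition}\label{p:square}
Let $Q\subset\R^2$ be a square of side $r$. Let $v\in W^{2,2}(4Q;\R^2)$ satisfy $e(v)=\mu N+F$, with $\mu,N,F$ of class $W^{1,2}$, $N,F$ symmetric, $\mu\geq1$ and $|N|\leq1$. With $\mathfrak g$ as in \eqref{e:g} and $w:=w(v)$, set
\[
E:=\big\{y\in Q:\,|w|>\max\{L,2\mu\}\big\},\qquad\bar N:=\fint_{4Q}N\d y,
\]
and let $m\geq\int_{4Q}\mathfrak g\d y$. Then
\begin{equation}\label{e:bad}
L|E|\leq C\int_{4Q}\mu|N|\d y+Crm.
\end{equation}
If in addition $m\leq r^{1/2}$, then
\begin{equation}\label{e:good}
L|E|\leq Cr^{\gamma/2}m+Cr^{-\gamma/2}\int_{4Q}\mu|N-\bar N|\d y.
\end{equation}
The constant $C$ depends only on $n$.
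\end{proposition}
\begin{proof}
Let $\eta_0$ be a cut-off function with compact support in $4Q$, equal to $1$ on $2Q$, with $|\nabla\eta_0|\leq C/r$. For any constant matrix $A$
\[
e(\eta_0v)=\eta_0\mu A+\eta_0\mu(N-A)+(\eta_0F+v\odot\nabla\eta_0),
\]
and the $q$-th power of the last term has integral at most $Cr^{-q}m$. Lemma~\ref{l:weak} and \eqref{e:param} then yield
\begin{equation}\label{e:weakQ}
L\,\big|\{y\in2Q:\,|w|>L/8\}\big|\leq C\kappa^{1/2}\int_{4Q}\mu|N-A|\d y+C\kappa\,rm.
\end{equation}
This is true if $A$ is definite with eigenvalue ratio $\kappa$, and also for $A=0$, $\kappa=1$ (take $\lambda=0$ in the lemma). The latter choice gives \eqref{e:bad}. To prove \eqref{e:good} we assume $m\leq r^{1/2}$ and distinguish two cases.
\smallskip

\noindent\textbf{Case 1:} \textit{either $\bar N>-\delta\,\Id$ or $\bar N<\delta\,\Id$.}
Take $A:=\bar N+2\delta\,\Id$ or $A:=\bar N-2\delta\,\Id$, respectively. Then $A$ is definite, $\kappa\leq3/\delta$ and $|N-A|\leq|N-\bar N|+3\delta$. By \eqref{e:weakQ}
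\[
L|E|\leq C\delta^{1/2}m+C\delta^{-1/2}\int_{4Q}\mu|N-\bar N|\d y+C\delta^{-1}rm,
\]
which implies \eqref{e:good}.
\smallskip

\noindent\textbf{Case 2:} \textit{$\bar N$ has one eigenvalue $\geq\delta$ and one $\leq-\delta$.}
Let $\xi_\pm,c_\pm$ be given by Lemma~\ref{l:null} for $A_0=\bar N$. From now on they are evaluated at $N(y)$.

\smallskip
\noindent\textbf{Step 1:} \textit{Transport along the characteristic directions.}
For $k=1,2$ one has the identity $\partial_kw=\partial_2e_{1k}-\partial_1e_{2k}$, where $e=e(v)$. Inserting $e=\mu N+F$, we find for every unit vector $\xi$
\[
\big|\xi\cdot\nabla w-(N\xi)\wedge\nabla\mu\big|\leq C(\mu|\nabla N|+|\nabla F|).
\]
Where $|N-\bar N|\leq\delta/2$ we have $(N\xi_\pm)\wedge\nabla\mu=-c_\pm\,\xi_\pm\cdot\nabla\mu$. Hence the functions $z_\pm:=w+c_\pm\mu\in W^{1,1}(4Q)$ satisfy
\begin{equation}\label{e:transport}
|\xi_\pm\cdot\nabla z_\pm|\leq\frac C\delta\big(\mu|\nabla N|+|\nabla F|\big)\leq\frac C\delta\,\mathfrak g\qquad\text{a.e.\ on }\{|N-\bar N|\leq\delta/2\}.
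\end{equation}
The point is that $\nabla\mu$ has disappeared. On the same set $|c_\pm|=|N\xi_\pm|\leq1$.

\smallskip
\noindent\textbf{Step 2:} \textit{Two vector fields with small divergence.}
We choose three cut-off functions with values in $[0,1]$:
\begin{itemize}
\item $\eta\in C^1_c(2Q)$, with $\eta=1$ on $Q$ and $|\nabla\eta|\leq C/r$;
\item $g\in C^1(\R)$, with $g(t)=0$ for $|t|\leq\frac14$ and $g(t)=1$ for $|t|\geq\frac12$;
\item $\chi$ on $\M^{2\times2}_{sym}$, with Lipschitz constant $4/\delta$, $\chi(A)=1$ for $|A-\bar N|\leq\delta/4$ and $\chi(A)=0$ for $|A-\bar N|\geq\delta/2$.
\end{itemize}
Define
\[
X_\pm:=\eta\,\chi(N)\,g(z_\pm/L)\,\xi_\pm\in W^{1,1}(\R^2;\R^2),\qquad G:=\{y\in2Q:\,|w|+\mu>L/4\}.
\]
Then $|X_\pm|\leq1$ and $X_\pm=0$ outside $G$. By \eqref{e:weakQ} with $A=0$ and Chebyshev's inequality,
\begin{equation}\label{e:G}
|G|\leq Cm/L.
\end{equation}
We have
\[
\dv X_\pm=g(z_\pm/L)\,\dv\big(\eta\,\chi(N)\xi_\pm\big)+L^{-1}\eta\,\chi(N)\,g'(z_\pm/L)\,\xi_\pm\cdot\nabla z_\pm.
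\]
The first term vanishes a.e.\ outside $G$. Since $\mu\geq1$ we have $\int_{4Q}|\nabla N|^2\leq m$, and moreover $rL^{1/2}\geq1$. So \eqref{e:transport} and \eqref{e:G} give
\[
\|\dv X_\pm\|_{L^1}\leq C\Big(\frac{|G|}r+\frac{|G|^{1/2}m^{1/2}}\delta+\frac m{\delta L}\Big)\leq\frac{Cm}{\delta L^{1/2}}.
\]

\smallskip
\noindent\textbf{Step 3:} \textit{Conclusion.}
Let $Z:=\{y\in Q:\,|N-\bar N|>\delta/4\}$. On $E\setminus Z$ we have $|z_\pm|\geq|w|-\mu>L/2$, so that $X_\pm=\xi_\pm$ there. Thus $X_+\wedge X_-$ is nonnegative everywhere and at least $\delta/3$ on $E\setminus Z$. By Lemma~\ref{l:wedge},
\[
L|E\setminus Z|\leq\frac{CL}\delta\Big(\frac mL\Big)^{1/2}\frac m{\delta L^{1/2}}=C\,\frac{m^{1/2}}{\delta^2}\,m\leq Cr^{\frac14-2\gamma}m\leq Cr^{\gamma/2}m,
\]
as $\gamma\leq\frac1{10}$. To estimate $Z$ we use the planar Sobolev-Poincar\'e inequality with exponent $p:=7(2n+1)$:
\[
|Z|\leq\Big(\frac4\delta\Big)^p\int_{4Q}|N-\bar N|^p\d y\leq Cr^2\Big(\frac{m^{1/2}}\delta\Big)^p\leq Cr^2\,r^{3p/20}\leq Cr^2\,\frac rL.
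\]
Since $r^2\leq\int_{4Q}\mu\leq m$, we get $L|Z|\leq Crm$, and \eqref{e:good} follows.
\end{proof}

\subsection{A slicing argument}
It remains to add up Proposition~\ref{p:square} over the two-dimensional slices and to show that the squares with $m>r^{1/2}$ carry little strain.

\begin{proof}[Proof of Theorem~\ref{t:korn}]
Constants depend on $n$ and $\Lambda$. We may assume that $w=\frac12(\partial_2v_1-\partial_1v_2)$ and that $L\geq10^{2n}$, and we define $r$ by \eqref{e:param}. Write $x=(y,t)\in\R^2\times\R^{n-2}$; for $n=2$ the variable $t$ is absent. Let $N'$ and $F'$ be the upper left $2\times2$ blocks of $N$ and $F$. For a.e.\ $t$, the planar field $(v_1,v_2)(\cdot,t)$ is of class $W^{2,2}$ and has strain $\mu N'+F'$.

Fix a grid of squares of side $r$ in $\R^2$, and let $\mathcal Q_t$ be the family of those squares $Q$ for which $Q\times\{t\}$ meets $B_1$. The sets $4Q\times\{t\}$, $Q\in\mathcal Q_t$, lie in $B_2$ and have bounded overlap. Proposition~\ref{p:square} applies to each of them with
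\[
m(Q,t):=\int_{4Q}\mathfrak g(y,t)\d y,\qquad\bar N(Q,t):=\fint_{4Q}N'(y,t)\d y.
\]
By the first bound in \eqref{e:K},
\begin{equation}\label{e:summ}
\int\sum_{Q\in\mathcal Q_t}m(Q,t)\d t\leq C,
\end{equation}
and by the second one
\[
\int\sum_{Q\in\mathcal Q_t}\int_{4Q}\mu\,|N'-\bar N(Q,t)|\d y\d t\leq\frac C{r^2}\int_{\{h\in\R^2:\,|h|\leq6r\}}\int_{B_2}\mu\,|\Delta_{(h,0)}N|\d x\d h\leq Cr^\gamma.
\]
Call $(Q,t)$ \emph{bad} if $m(Q,t)>r^{1/2}$, and let $Y\subset B_2$ be the union of the sets $4Q\times\{t\}$ over the bad pairs. Using \eqref{e:bad} for the bad pairs and \eqref{e:good} for the others, we obtain
\begin{equation}\label{e:sum}
L\,\big|\{x\in B_1:\,|w|>\max\{L,2\mu\}\}\big|\leq Cr^{\gamma/2}+C\int_Y\mu|N'|\d x.
\end{equation}

To bound the last integral, note that $|N'|\leq C\sum_\xi|N\xi\cdot\xi|$, where $\xi$ ranges over $\euno$, $\edue$ and $(\euno+\edue)/\sqrt2$. Fix one such $\xi$, and set $a:=N\xi\cdot\xi$ and $Y_\xi:=Y+\R\xi$. In each slice, $Y_\xi$ consists of one strip of width at most $6r$ for each bad square. By \eqref{e:summ}, the integral in $t$ of the number of bad squares is at most $Cr^{-1/2}$. Therefore
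\[
|Y_\xi\cap B_3|\leq Cr^{1/2}.
\]
Let $R:=r^{1/(4n)}$ and $a_R:=a*\varrho_R$, so that $|a_R|\leq1$ and $|\nabla a_R|\leq C/R$ in $B_3$. Let $\eta\in C^1_c(B_3;[0,1])$ be equal to $1$ on $B_2$. We multiply the identity
\[
\mu a=\partial_\xi(v\cdot\xi)-F\xi\cdot\xi
\]
by $\eta a_R$ and integrate over $Y_\xi$. As $Y_\xi$ is a union of lines parallel to $\xi$, we can integrate by parts along them. With H\"older's inequality this gives
\[
\int_{Y_\xi}\eta\,\mu\,a\,a_R\d x\leq\frac CR\int_{Y_\xi\cap B_3}(|v|+|F|)\d x\leq\frac CR\,|Y_\xi\cap B_3|^{1/n}\leq Cr^{1/(4n)}.
\]
On the other hand $\int_{B_3}\mu|a-a_R|\d x\leq\Lambda R^\gamma$ by \eqref{e:K}. Hence $\int_Y\mu a^2\d x\leq Cr^{\gamma/(4n)}$, and by the Cauchy-Schwarz inequality
\[
\int_Y\mu|N'|\d x\leq Cr^{\gamma/(8n)}=CL^{-\gamma/(16n^2)}.
\]
Together with \eqref{e:sum} this proves \eqref{e:tail}. Integrating \eqref{e:tail} in $L$ bounds the integral of $|w|$ over $B_1\cap\{|w|>2\mu\}$. Since $|w|\leq2\mu$ elsewhere and $|e(v)|\leq\mu+|F|$, the last assertion follows.
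\end{proof}

\section{Proof of the main result}\label{s:proof}

We approximate the given minimizer by solutions of
\begin{equation}\label{e:visc}
-\dv\big(Df(e(v))+\e\,e(v)\big)=b\quad\text{in a ball $B$,}
\end{equation}
and we verify \eqref{e:K} uniformly in $\e$. The map $\xi\mapsto Df(\xi)+\e\xi$ is Lipschitz and strongly monotone. So, by difference quotients and Korn's inequality in $L^2$, weak solutions $v\in W^{1,2}(B;\R^n)$ with $b\in L^2$ belong to $W^{2,2}_{loc}(B;\R^n)$.

\subsection{Preliminary lemmas}

\begin{lemma}\label{l:approx}
Let $u$ be a local minimizer and $B(x_0,2\rho)\Subset\Omega$. Assume that $\rho\|b\|_{L^\infty(B(x_0,2\rho))}$ is smaller than a suitable constant depending on $n$ and $C_0$, and set $B:=B(x_0,\rho)$. There are $\e_k\to0^+$, $b_k\to b$ in $C^2(\overline B;\R^n)$, and weak solutions $v_k\in W^{1,2}(B;\R^n)$ of \eqref{e:visc} with data $\e_k,b_k$, such that
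\[
v_k\to u\text{ in }L^1(B;\R^n),\quad\e_k\|v_k\|^2_{W^{1,2}(B)}\to0,\quad\limsup_{k}\int_Bf(e(v_k))\d x\leq\F(u,B(x_0,2\rho)).
\]
\end{lemma}
\begin{proof}
Let $B'$ be a ball with $B\Subset B'\Subset B(x_0,2\rho)$ and $\F(u,\partial B')=0$, and let $u_k:=u*\varrho_{1/k}$. By \eqref{e:jensen}, $\limsup_k\F(u_k,B')\leq\F(u,B')$. Choose $\e_k\to0^+$ with $\e_k\|u_k\|^2_{W^{1,2}(B')}\to0$, and let $\Phi(x):=\exp(-|x|^2)$. Among the maps $z\in W^{1,2}_0(B;\R^n)$, extended by zero, let $z_k$ minimize the convex and coercive functional
\[
\F(u_k+z,B')-\int_Bb\cdot z\d x+\frac{\e_k}2\int_B|e(u_k+z)|^2\d x+\frac12\int_{\R^n}|\Phi*z|^2\d x.
\]
Then $v_k:=u_k+z_k$ solves \eqref{e:visc} with $b_k:=b-\Phi*\Phi*z_k$. Comparison with $z=0$ gives
\begin{equation}\label{e:compar}
\F(v_k,B')+\frac{\e_k}2\int_B|e(v_k)|^2\d x+\frac12\|\Phi*z_k\|^2_{L^2}\leq\F(u,B')+\int_Bb\cdot z_k\d x+o(1).
\end{equation}
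By (H1), \eqref{e:poinc} and the smallness assumption, $(z_k)$ is bounded in $BD$. Along a subsequence it converges in $L^1$ to some $z\in BD(\R^n)$ supported in $\overline B$. Lower semicontinuity, \eqref{e:compar} and \eqref{e:min} yield
\[
\F(u+z,B')+\limsup_k\frac{\e_k}2\int_B|e(v_k)|^2\d x+\frac12\|\Phi*z\|^2_{L^2}\leq\F(u,B')+\int b\cdot z\d x\leq\F(u+z,B').
\]
The middle term is finite. Thus $\e_k\int_B|e(v_k)|^2\d x\to0$ and $\Phi*z=0$. The Fourier transform of $\Phi$ never vanishes, so $z=0$. It follows that $v_k\to u$ in $L^1$ and $b_k\to b$ in $C^2$. The remaining claims are consequences of Korn's inequality for $z_k$ and of \eqref{e:compar}.
\end{proof}

\begin{lemma}\label{l:stress}
Let $\e\in(0,1]$ and let $v\in W^{1,2}(B;\R^n)$ be a weak solution of \eqref{e:visc} with
\[
\int_B\big(|v|+f(e(v))\big)\d x+\e\|v\|^2_{W^{1,2}(B)}+\|b\|_{C^2(B)}\leq M.
\]
Set $e:=e(v)$, $\sigma:=Df(e)$ and $\mu:=\mathsf m(e)$. Then, for every ball $B''\Subset B$ and $|h|\leq\frac14\mathrm{dist}(B'',\partial B)$,
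\begin{align}
\int_{B''}\big(|v|^q+\mu+|\sigma|^2+|\nabla\sigma|^2+\mu|\nabla\Pi\sigma|^2\big)\d x&\leq C,\label{e:stress1}\\
\int_{B''}\mu\,|\Delta_h\Pi\sigma|^2\d x&\leq C|h|^{1/2},\label{e:stress2}
\end{align}
where $C$ depends on $n,f,M,B,B''$, but not on $\e$.
\end{lemma}
\begin{proof}
We write $\tau:=\sigma+\e e\in W^{1,2}_{loc}$ for the total stress, and $\sigma=\Pi\sigma+P\,\Id$, with $P=0$ if $\Pi$ is the identity.
\smallskip

\noindent\textbf{Step 1:} \textit{Bounds of order zero.}
By convexity and $f\geq0$, we have $\sigma:\zeta\leq f(e+\zeta)$ for every $\zeta\in\Ms$. Take $\zeta=t\,\Pi\sigma$ with $t\to+\infty$, and then $\zeta=\theta(\sigma-\Pi\sigma)$ with $\theta>0$ small. By (H1) we get $|\Pi\sigma|\leq C$ and $|\sigma|^2\leq C(1+f(e))$. By (H2), $\mu\leq C(1+|e|)$ and
\begin{equation}\label{e:emu}
|e|\leq\mu+C(1+|\sigma|).
\end{equation}
Therefore, with all norms taken on $B$,
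\begin{equation}\label{e:zero}
\|v\|_{L^q}+\|e\|_{L^1}+\|\mu\|_{L^1}+\|e-\Pi e\|_{L^2}+\|\sigma\|_{L^2}+\|\Pi\sigma\|_{L^\infty}\leq C.
\end{equation}
Equation \eqref{e:visc} reads $\nabla P=-\dv(\Pi\sigma+\e e)-b$. Hence
\begin{equation}\label{e:gradtau}
|\nabla\tau|\leq C\big(|\nabla\Pi\sigma|+\e|\nabla e|+1\big).
\end{equation}
Moreover, for $\psi\in L^2(B)$ with zero average,
\[
\int_BP\psi\d x=\int_B\big(b\cdot\mathcal B\psi-\Pi\sigma:\nabla\mathcal B\psi\big)\d x-\e\int_Be:\nabla\mathcal B\psi\d x.
\]
With $s=\frac{2n}{2n-1}$, the first integral on the right is bounded by $C\|\psi\|_{L^s}$ and the last term by $C\sqrt\e\,\|\psi\|_{L^2}$. The average of $P$ is bounded by \eqref{e:zero}. By duality we can thus split $P$, and with it $\tau$, so that
\begin{equation}\label{e:split}
\tau=\tau_1+\tau_2,\qquad\|\tau_1\|_{L^{2n}(B)}\leq C,\qquad\|\tau_2\|_{L^2(B)}\leq C\sqrt\e.
\end{equation}

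\smallskip
\noindent\textbf{Step 2:} \textit{Proof of \eqref{e:stress1}.}
Let $\phi=\eta^2$, where $\eta$ is smooth, equal to $1$ on $B''$, and supported within distance $\frac14\mathrm{dist}(B'',\partial B)$ of $B''$. For compactly supported $\zeta\in W^{1,2}$ we have
\begin{equation}\label{e:diffeq}
\int\partial_k\tau:\nabla\zeta\d x=\int\partial_kb\cdot\zeta\d x.
\end{equation}
Taking $\zeta=\phi\,\partial_kv$, summing over $k$, and writing $\partial_kv_i=2e_{ik}-\partial_iv_k$, we obtain
\[
\int\phi\,\partial_k\tau:\partial_ke=-\int\partial_k(\phi\,\partial_kb)\cdot v-2\int\partial_k\tau_{ij}\,\partial_j\phi\,e_{ik}+\int\partial_k\tau_{ij}\,\partial_j\phi\,\partial_iv_k.
\]
The last term contains the full gradient. We remove it by taking $\zeta=v_k\nabla\phi$ in \eqref{e:diffeq}. As $\tau$ is symmetric, a further integration by parts gives
\[
\int\partial_k\tau_{ij}\,\partial_j\phi\,\partial_iv_k=\int v_k\,\partial_kb\cdot\nabla\phi+\int\tau_{ij}\big(\partial_{ij}\phi\,\dv v+v_k\,\partial_{ijk}\phi\big).
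\]
The terms containing $b$ are bounded by $CM^2$. By \eqref{e:zero},
\[
\int_B|\tau||\dv v|\leq C\int_B\big(|e|+|P||e-\Pi e|+\e|e|^2\big)\leq C,
\]
and by \eqref{e:split}
\[
\int_B|\tau||v|\leq\|\tau_1\|_{L^n}\|v\|_{L^q}+\|\tau_2\|_{L^2}\|v\|_{L^2}\leq C.
\]
Passing to the limit in difference quotients, (H3) gives $|\nabla\sigma|^2+\mu|\nabla\Pi\sigma|^2\leq C_0\,\partial_k\sigma:\partial_ke$ a.e. In view of \eqref{e:gradtau} and \eqref{e:emu} we conclude that
\[
\int\eta^2\big(|\nabla\sigma|^2+\mu|\nabla\Pi\sigma|^2+\e|\nabla e|^2\big)\leq C+C\int\eta\,\big(|\nabla\Pi\sigma|(\mu+|\sigma|)+\e|\nabla e||e|\big).
\]
The left hand side is finite because $v\in W^{2,2}_{loc}$. By Young's inequality it is bounded by $C+C\int_B(\mu+|\sigma|^2+\e|e|^2)\leq C$. This proves \eqref{e:stress1}.

\smallskip
\noindent\textbf{Step 3:} \textit{Proof of \eqref{e:stress2}.}
We test the equation $-\dv\Delta_h\tau=\Delta_hb$ with $\phi\,\Delta_hv$. By (H3) and \eqref{e:split},
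\[
\int\phi\,\mu\,|\Delta_h\Pi\sigma|^2\leq C\int_{\mathrm{spt}\,\phi}(|\Delta_h\tau|+1)|\Delta_hv|\leq C\|\Delta_hv\|_{L^s(\mathrm{spt}\,\phi)}+C\sqrt\e\,\|\Delta_hv\|_{L^2(\mathrm{spt}\,\phi)}.
\]
The first term is at most $C|h|^{1/2}$, by Lemma~\ref{l:transl} applied to $v$ times a cut-off function. The second is at most $C|h|\sqrt\e\,\|\nabla v\|_{L^2(B)}\leq C|h|$.
\end{proof}

\subsection{Proof of the $BV$ regularity}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $\rho>0$ so small that, for every $x_0\in\overline A$, $B(x_0,2\rho)\subset A'$ and Lemma~\ref{l:approx} applies. Let $(v_k)$ be the sequence given there, and set
\[
\sigma_k:=Df(e(v_k)),\qquad\mu_k:=\mathsf m(e(v_k)),\qquad N_k:=\mathsf N(\Pi\sigma_k),\qquad F_k:=\mathsf F(\sigma_k).
\]
These functions are in $W^{1,2}_{loc}(B)$. By (H2) we have $e(v_k)=\mu_kN_k+F_k$, and
\[
|\nabla N_k|\leq C|\nabla\Pi\sigma_k|,\quad|\Delta_hN_k|\leq C|\Delta_h\Pi\sigma_k|,\quad|F_k|\leq C(1+|\sigma_k|),\quad|\nabla F_k|\leq C|\nabla\sigma_k|.
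\]
For $k$ large, Lemma~\ref{l:stress} applies with $B''=B(x_0,\rho/2)$ and with $M$ depending only on the quantities listed in the statement. By \eqref{e:stress2} and the Cauchy-Schwarz inequality, $\int_{B''}\mu_k|\Delta_hN_k|\d x\leq C|h|^{1/4}$ for $|h|\leq\rho/8$. Recalling \eqref{e:stress1} and $q\leq2$, we see that the rescaled maps $\frac8\rho\,v_k(x_0+\frac\rho8\,\cdot)$ satisfy \eqref{e:K} with $\gamma=\frac1{10}$ and $\Lambda$ independent of $k$. Theorem~\ref{t:korn} gives
\[
\int_{B(x_0,\rho/8)}|\nabla v_k|\d x\leq C.
\]
Since $v_k\to u$ in $L^1$, we infer that $u\in BV(B(x_0,\rho/8);\R^n)$ with $|Du|(B(x_0,\rho/8))\leq C$. We conclude by covering $\overline A$ with finitely many such balls.
\end{proof}

\section{Some applications}\label{s:appl}

\subsection{Hencky plasticity}
Let $\Pi$ be the deviatoric projection. Let $\mathbb A$ be a symmetric positive definite operator on $\Ms$, the compliance tensor. Let $K$ be a compact convex set of deviatoric matrices containing $0$ in its relative interior. The Hencky energy density is
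\begin{equation}\label{e:hencky}
f(\xi):=\max\Big\{\sigma:\xi-\frac12\mathbb A\sigma:\sigma\ :\ \sigma\in\Ms,\ \Pi\sigma\in K\Big\}.
\end{equation}
The von Mises criterion corresponds to $K$ being a ball, and Hill's criterion to $K$ being an ellipsoid.

\begin{theorem}\label{t:hencky}
Assume that $\partial K$ is of class $C^2$ with positive principal curvatures, and let $b\in C^2(\Omega;\R^n)$. Then every local minimizer for the density \eqref{e:hencky} belongs to $BV_{loc}(\Omega;\R^n)$.
\end{theorem}
\begin{proof}
We check (H1)-(H3). The upper bound in (H1) is clear as $K$ is bounded. The lower bound follows by testing \eqref{e:hencky} with $\sigma=\theta\,\Pi\xi/|\Pi\xi|+\theta(\xi-\Pi\xi)$, for $\theta>0$ small. Being the conjugate of a strongly convex function, $f$ has a Lipschitz gradient, and $\sigma=Df(\xi)$ is the maximizer in \eqref{e:hencky}.

Let $\nu$ be the outer unit normal to $\partial K$, extended to a Lipschitz map on $\Ms$ with $|\nu|\leq1$. By optimality, the plastic strain $p:=\xi-\mathbb A\sigma$ vanishes if $\Pi\sigma$ is interior to $K$, and $p=|p|\,\nu(\Pi\sigma)$ in any case. So (H2) holds with
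\[
\mathsf m(\xi):=1+|\xi-\mathbb A\,Df(\xi)|,\qquad\mathsf N:=\nu,\qquad\mathsf F(\sigma):=\mathbb A\sigma-\nu(\Pi\sigma).
\]
By the curvature assumption there is $c>0$ such that $\nu(S):(S-S')\geq c|S-S'|^2$ for all $S\in\partial K$ and $S'\in K$. Therefore, with $p':=\xi'-\mathbb A\sigma'$,
\begin{align*}
(\sigma-\sigma'):(\xi-\xi')&=\mathbb A(\sigma-\sigma'):(\sigma-\sigma')+p:(\sigma-\sigma')+p':(\sigma'-\sigma)\\
&\geq c'|\sigma-\sigma'|^2+c\,|p|\,|\Pi(\sigma-\sigma')|^2
\end{align*}
for some $c'>0$, which is (H3).
\end{proof}

\begin{remark}
The space $BV_{loc}$ cannot be replaced by $SBV_{loc}$ or by $W^{1,1}_{loc}$. Let $\mathbb A$ be the identity, $K$ the unit ball and $b=0$. If $t\mapsto\psi(t)-\sqrt2\,t$ is any non-decreasing function, then $u(x)=\psi(x_2)\euno$ has the constant stress $\sqrt2\,\euno\odot\edue$. It is a local minimizer by the argument in Step~3 of Proposition~\ref{p:corner} below.
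\end{remark}

\subsection{Radial integrands with degenerate ellipticity}

\begin{theorem}\label{t:radial}
Let $\ell:[0,+\infty)\to\R$ be Lipschitz and non-decreasing, with $\ell(t)\geq\max\{1,t\}$ and $t/\ell(t)$ non-decreasing. For either choice of $\Pi$ and for $k_0>0$, let
\[
f(\xi):=\int_0^{|\Pi\xi|}\frac t{\ell(t)}\d t+\frac{k_0}2|\xi-\Pi\xi|^2.
\]
If $b\in C^2(\Omega;\R^n)$, every local minimizer belongs to $BV_{loc}(\Omega;\R^n)$.
\end{theorem}
\begin{proof}
The function $f$ is convex, of class $C^1$, and satisfies (H1). With $\mathsf m(\xi):=\ell(|\Pi\xi|)$ we have $\xi=\mathsf m(\xi)\Pi\sigma+k_0^{-1}(\sigma-\Pi\sigma)$ and $|\Pi\sigma|\leq1$. So (H2) holds with $\mathsf N$ the projection onto the unit ball. For $S=\Pi\sigma$, $S'=\Pi\sigma'$, $\mu=\mathsf m(\xi)$ and $\mu'=\mathsf m(\xi')$,
\[
(S-S'):(\mu S-\mu'S')=\frac{\mu+\mu'}2|S-S'|^2+\frac12(\mu-\mu')\big(|S|^2-|S'|^2\big).
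\]
The last term is nonnegative, since both $\mu$ and $|S|$ are non-decreasing functions of $|\Pi\xi|$. This gives (H3).
\end{proof}

When $\Pi$ is the identity, $\ell(t)=(1+t^{a-1})^{1/(a-1)}$ with $a\geq2$ gives an integrand with ellipticity exponent $a$, the case $a=3$ being the area integrand. Thus the full gradient of a minimizer remains a measure for arbitrarily large $a$, and also in the limit case $\ell(t)=\max\{1,t\}$.

\subsection{The structure of plastic slips}
By Theorem~\ref{t:main} the whole $BV$ calculus applies to minimizers. For instance, $\varphi\circ u\in BV_{loc}$ for every Lipschitz map $\varphi$, so that $u$ can be truncated. We single out one consequence of mechanical interest.

\begin{corollary}\label{c:slips}
Let $u$ be as in Theorem~\ref{t:main}. There are a bounded Borel map $a:\Omega\to\R^n$ and, for $i=1,\dots,n$ and a.e.\ $t\in\R$, countably $\H^{n-1}$-rectifiable sets $\Sigma_{i,t}$ with unit normals $\nu_{i,t}$, such that
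\[
E^su=\sum_{i=1}^n\int_\R a\odot\nu_{i,t}\ \H^{n-1}\res\Sigma_{i,t}\d t,\qquad|E^su|=\sum_{i=1}^n\int_\R|a\odot\nu_{i,t}|\ \H^{n-1}\res\Sigma_{i,t}\d t.
\]
If $\Pi$ is the deviatoric projection, then $a\cdot\nu_{i,t}=0$ $\H^{n-1}$-a.e.\ on $\Sigma_{i,t}$, for a.e.\ $t$.
\end{corollary}
\begin{proof}
By Alberti's rank-one theorem \cite{Alb}, $D^su$ is concentrated on a Lebesgue negligible Borel set $Y$ on which its polar is $\hat a\otimes\nu$, with $|\hat a|=|\nu|=1$. Let $Y_i$ be the set of points of $Y$ at which $i$ is the first index maximizing $|\hat a_i|$. Put $a:=\hat a/\hat a_i$ on $Y_i$ and $a:=0$ outside $Y$. Then $Du\res Y_i=a\otimes Du_i\res Y_i$. Let $\Sigma_{i,t}$ be the part in $Y_i$ of the reduced boundary of $\{u_i>t\}$. By the coarea formula \cite[Theorem~3.40]{AFP}, $|Du_i|\res Y_i=\int_\R\H^{n-1}\res\Sigma_{i,t}\d t$, and for a.e.\ $t$ the inner normal $\nu_{i,t}$ agrees $\H^{n-1}$-a.e.\ with the polar of $Du_i$. This gives both identities. The last claim follows from $\mathrm{tr}\,E^su=0$.
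\end{proof}

\section{Comments on the assumption on the yield surface}\label{s:comments}

The flow rule enters our proof through the fact that the stress determines the direction of the plastic strain in a Lipschitz way. At a corner of the yield surface this is no longer so, and we show that the conclusion then fails. The construction is a staircase laminate in the spirit of \cite{CFM}, kept inside a cone of strains.

\begin{proposition}\label{p:corner}
Let $n=2$, let $\Omega$ be a disc and $b=0$. Let $f$ be given by \eqref{e:hencky}, with $\mathbb A$ the identity and $K:=\{S\in\M^{2\times2}_{sym}:\,\mathrm{tr}\,S=0,\ |S_{11}|+|S_{12}|\leq1\}$. Then there is a local minimizer $u\in BD(\Omega)\cap C(\overline\Omega;\R^2)$ which does not belong to $BV_{loc}(\Omega;\R^2)$.
\end{proposition}
\begin{proof}
The normal cone to $K$ at the vertex $\sigma_0:=2\,\euno\odot\edue$ is
\[
\mathcal C:=\{p\in\M^{2\times2}_{sym}:\,\mathrm{tr}\,p=0,\ p_{12}\geq|p_{11}|\}.
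\]
Set $G(\alpha,\beta):=\alpha\,\euno\otimes\edue+\beta\,\edue\otimes\euno$. If a trace-free matrix is within distance $\frac14$ of some $G(\alpha,\beta)$ with $\alpha+\beta\geq1$, its symmetric part lies in $\mathcal C$.
\smallskip

\noindent\textbf{Step 1:} \textit{Lamination.}
Let $D$ be a bounded open set, $s,\theta>0$, and $H\in\{\euno\otimes\edue,\edue\otimes\euno\}$. We claim that there are a divergence free Lipschitz map $\varphi$ with compact support in $D$, and open sets $D^\pm\subset D$, such that $|\varphi|\leq\theta$, $\nabla\varphi$ is within distance $\theta$ of the segment $[-sH,H]$, and
\begin{gather*}
\nabla\varphi=H\text{ in }D^+,\qquad\nabla\varphi=-sH\text{ in }D^-,\\
|D^+|\geq\frac{(1-\theta)s}{1+s}|D|,\qquad|D^-|\geq\frac{1-\theta}{1+s}|D|.
\end{gather*}
Indeed, say $H=\euno\otimes\edue$. Let $\omega\in C^{1,1}(\R)$ be periodic, with $\omega''=1$ on an interval covering the fraction $\frac s{1+s}$ of the period and $\omega''=-s$ on the rest. Let $\eta\in C^\infty_c(D;[0,1])$ equal $1$ on a sufficiently large open subset of $D$. Then $\varphi:=(\partial_2\psi,-\partial_1\psi)$ with $\psi(x):=j^{-2}\eta(x)\omega(jx_2)$ has the required properties for $j$ large. The other case is symmetric.
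\smallskip

\noindent\textbf{Step 2:} \textit{Iteration.}
Start from the linear map with gradient $G(1,1)$ and from a disc $D_1\Subset\Omega$. Suppose that the current map has gradient $G(k,k)$ on an open set $D_k$. Add to it the map of Step~1 on $D_k$, with $H=\edue\otimes\euno$ and $s=2k-1$. The gradient becomes $G(k,1-k)$ on $T_k:=D^-$, which is never modified again, and $G(k,k+1)$ on $D^+$. On the latter set apply Step~1 with $H=\euno\otimes\edue$ and $s=2k$. This produces an open set $D_{k+1}$ on which the gradient is $G(k+1,k+1)$.

In the $j$-th use of Step~1 we take $\theta=2^{-j-2}$, so that the product of all the factors $1-\theta$ exceeds $\frac12$. As $\frac{2k-1}{2k}\cdot\frac{2k}{2k+1}=\frac{2k-1}{2k+1}$, we get
\[
|T_k|\geq\frac{|D_1|}{4k(2k-1)}.
\]
The maps $v_j$ so constructed converge uniformly to a map $v$. All the segments used lie in $\{G(\alpha,\beta):\,\alpha+\beta\geq1\}$, so $e(v_j)\in\mathcal C$ a.e. Hence $\int_\Omega|e(v_j)|\leq2\int_\Omega e_{12}(v_j)=2|\Omega|$. Thus $v\in BD(\Omega)$ and $Ev$ takes values in the closed convex cone $\mathcal C$. On the disjoint open sets $T_k$ we have $\nabla v=G(k,1-k)$. Since $\sum_kk|T_k|=+\infty$, $v\notin BV(D_1;\R^2)$.
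\smallskip

\noindent\textbf{Step 3:} \textit{Minimality.}
Set $u(x):=\sigma_0x+v(x)$. By \eqref{e:hencky}, $f(\xi)\geq\sigma_0:\xi-\frac12|\sigma_0|^2$ with equality on $\sigma_0+\mathcal C$, and $f^\infty(\xi)\geq\sigma_0:\xi$ with equality on $\mathcal C$. If $z\in BD(\Omega)$ has compact support in $A$, then $Ez(A)=0$, and so
\[
\F(u+z,A)\geq\sigma_0:Eu(A)-\tfrac12|\sigma_0|^2|A|=\F(u,A).\qedhere
\]
\end{proof}

The strains of the maps $v_j$ stay at bounded distance from a fixed half-line. After mollification, they show that in Theorem~\ref{t:korn} the bound on $\nabla F$ cannot be replaced by a bound on $F$ in $L^\infty$, even when $N$ is constant.

This is also the reason why our argument is confined to the static theory. In the Prandtl-Reuss evolution the velocity satisfies a relation of the form $e(\dot u)=\mu N+F$, but $F$ contains the stress rate, for which no bound on a full derivative is available. We do not know whether the solutions of the evolution problem are in $BV_{loc}$. We also leave open the regularity up to the boundary, the rigid-plastic case, and the Tresca criterion in dimension three, whose yield surface has edges.

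\end{document}
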